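\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A Wiener criterion for waiting times]{A Wiener criterion for waiting times in the Hele-Shaw and Stefan problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which points of the initial boundary stay at rest under the Hele-Shaw flow. For every bounded NTA domain in $\R^n$, in particular for every bounded Lipschitz domain, we prove a necessary and sufficient condition of Wiener type and estimate the waiting time from both sides. We obtain a corresponding criterion for the one-phase Stefan problem.
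\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the initial motion of the free boundary in the Hele-Shaw problem
\begin{equation}\label{HS}
-\Delta p=\mu\quad\text{in }\Omega_t,\qquad p=0\ \text{ and }\ V_n=|\nabla p|\quad\text{on }\partial\Omega_t .
\end{equation}
Here $\Omega_0=\Omega$ is a bounded domain in $\R^n$, $n\ge2$, the source $\mu$ is a positive measure in $\Omega$, and $V_n$ is the outer normal velocity. The problem, also known as Laplacian growth, describes the injection of a viscous fluid into a thin cell or a porous medium. Global weak solutions are obtained from an obstacle problem \cite{EJ,Gu,GuS}. Although the sets $\Omega_t$ expand, a point of $\partial\Omega$ may remain on the free boundary for a positive time, its \emph{waiting time}.

King, Lacey and V\'azquez \cite{KLV} showed that acute planar corners wait and obtuse ones do not. Sakai \cite{Sa} studied planar corners in depth, including integral tests at right angles; see also \cite{JKim}. Gardiner and Sj\"odin \cite{GS} treated conical points in higher dimensions. Choi and Kim \cite{CK} gave conditions for waiting and for immediate motion in terms of the rate at which the initial pressure vanishes at the point, the quadratic rate being critical. They also considered the Stefan problem. For initial domains with small Lipschitz constant, Choi, Jerison and Kim \cite{CJK} found the speed of the front up to a constant. More recent results on corners and cones are in \cite{APW,AK,Li}, and a lower bound for the speed under an interior ball condition is in \cite{CKM}.

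To our knowledge, no necessary and sufficient condition for waiting was known for general Lipschitz domains, even in the plane. We give one for all non-tangentially accessible (NTA) domains in all dimensions. Let $G$ be the Green function of $\Omega$ with a fixed pole, let $d$ be the distance to $\partial\Omega$, and let $\sigma$ be the measure with density $(G/d)^2$. For a source with compact support in $\Omega$, a point $\xi\in\partial\Omega$ waits if and only if
\begin{equation}\label{wiener}
\int_0\frac{\sigma\big(\{G>d^2\}\cap B_r(\xi)\big)}{\sigma(B_r(\xi))}\,\frac{dr}{r}<\infty .
\end{equation}
We also find the waiting time up to a constant factor, allow sources that reach the boundary, and treat the Stefan problem. Condition \eqref{wiener} cannot be replaced by a condition on the rate at which the pressure vanishes at $\xi$. We construct two Lipschitz domains with the same rate such that the point waits in only one of them.

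The proof follows the ratio of the time-integrated pressure to $G$ through a sequence of shrinking balls. The scheme of the sufficiency proof is that of Kilpel\"ainen and Mal\'y \cite{KM}: we construct a sequence of levels, bound each increment by a small multiple of the preceding one plus a term of a Wiener sum, and add up. The difficulty is that near other boundary points the front may advance much further than the linear theory predicts. We control these points by a stopping time argument, using that an advance of size $\rho$ can only be caused by mass at depth at least of order $\rho$. Necessity comes from a superlinear recursion which blows up unless the Wiener sum converges. Integrals of the type \eqref{wiener} are familiar from the study of minimal thinness by Beurling \cite{Be}, Dahlberg \cite{Da} and Aikawa \cite{Ai93}.

The results are stated in Section 2. Section 3 collects estimates for the Green function and the Wiener integral. Section 4 proves a sufficient condition for a subsolution to vanish at a boundary point, and Section 5 proves a matching necessary condition. Section 6 derives the main results and ends with the example.

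\section{Statement of the main results}

Let $B_r(x)$ be the open ball of radius $r$ about $x$, and let $d(x)=\dist(x,\partial\Omega)$. Throughout, $\Omega$ is a bounded NTA domain in the sense of \cite{JK}. Thus there are $M>1$ and $r_*>0$ with the following two properties. For $y\in\partial\Omega$ and $r<r_*$, each of the sets $B_r(y)\cap\Omega$ and $B_r(y)\setminus\overline\Omega$ contains a ball of radius $r/M$. Any $x_1,x_2\in\Omega$ with $|x_1-x_2|\le2^k\min_i d(x_i)$, $k\ge1$, are joined by a Harnack chain of at most $Mk$ balls. Every bounded Lipschitz domain is NTA.

The source is a nonzero measure
\[
\mu=\mu_0+f\,dx,
\]
where $\mu_0\ge0$ is a finite measure with compact support in $\Omega$ and $0\le f\in L^\infty(\Omega)$. We extend $f$ by zero.

\begin{definition}\label{weak}
For $t>0$, let $w_t$ be the smallest nonnegative function on $\R^n$ satisfying $\Delta w_t\le\chi_{\R^n\setminus\Omega}-t\mu$ in the sense of distributions. The weak solution of \eqref{HS} is the family $\Omega_t=\{w_t>0\}$. The waiting time of $\xi\in\partial\Omega$ is
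\[
T(\xi)=\inf\{t>0:w_t(\xi)>0\}.
\]
\end{definition}

The function $w_t$ is the time integral of the pressure. It exists, has compact support, increases with $t$, is continuous outside $\supp\mu_0$, and satisfies
\begin{equation}\label{obst}
\Delta w_t=\chi_{\{w_t>0\}\setminus\Omega}-t\mu ;
\end{equation}
see \cite{GuS,GS}.

Let $G(x,z)$ be the Green function of $-\Delta$ in $\Omega$ and $\cG$ the Green operator. The initial pressure is $p_0=\cG\mu$. We fix $x_*\in\Omega$ and write $G=G(\cdot,x_*)$, extended by zero. We also fix $R>0$ such that $10^4R$ is less than $r_*$, $d(x_*)$ and $\dist(\supp\mu_0,\partial\Omega)$. For $y\in\partial\Omega$, $\lambda\ge0$ and Borel sets $E$, we put
\[
g(y,r)=\sup_{B_r(y)}G,\qquad E_\lambda=\{x\in\Omega:\lambda G(x)>d(x)^2\},\qquad \sigma(E)=\int_{E\cap\Omega}\frac{G^2}{d^2}\,dx .
\]

\begin{definition}
For $\xi\in\partial\Omega$ and $0<r\le R$, the Wiener integral is
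\[
W(\xi,r,\lambda)=\int_0^r\phi(\xi,s,\lambda)\,\frac{ds}s,\qquad\text{where}\quad \phi(\xi,s,\lambda)=\frac{\sigma(E_\lambda\cap B_s(\xi))}{\sigma(B_s(\xi))}.
\]
We further set
\[
\Lambda(\xi,r)=\sup\{\lambda\ge0:W(\xi,r,\lambda)\le1\},\qquad F(\xi,r)=\inf_{\Omega\cap B_r(\xi)}\frac{p_0}{G},\qquad
\Theta(\xi)=\inf_{0<r\le R}\frac{\Lambda(\xi,r)}{F(\xi,r)} .
\]
\end{definition}

Both $\Lambda$ and $F$ are nonincreasing in $r$. Condition \eqref{wiener} means that $W(\xi,R,1)<\infty$.

\begin{theorem}\label{main}
There is a constant $C=C(\Omega,x_*,R,\mu)$ such that
\begin{equation}\label{twosided}
C^{-1}\Theta(\xi)\le T(\xi)\le C\,\Theta(\xi)\qquad\text{for every }\xi\in\partial\Omega .
\end{equation}
If $f=0$, then $T(\xi)$ is comparable to $\Lambda(\xi,R)$, and $T(\xi)>0$ if and only if \eqref{wiener} holds.
\end{theorem}

\begin{remark}\rm
By Lemmas \ref{layer} and \ref{Lam} below, \eqref{wiener} holds if $g(\xi,r)=O(r^{2+\eps})$ for some $\eps>0$, and it fails unless $g(\xi,r)=o(r^2)$. This is the known dichotomy for corners and cones. The case $\mu=\chi_\Omega\,dx$ covers the flow with $-\Delta p=1$ in all of $\Omega_t$, since for that flow $\int_0^te^{t-s}p\,ds$ solves \eqref{obst} with $e^t-1$ in place of $t$.
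\end{remark}

For convex domains the answer takes a simpler form. We use the convention $1/0=\infty$.

\begin{corollary}\label{convex}
If $\Omega$ is a Lipschitz domain, then
\[
\sup_{0<r\le R}F(\xi,r)\int_0^r\frac{g(\xi,s)}{s^3}\,ds\le\frac{C}{T(\xi)} .
\]
If $\Omega$ is convex, the two sides are comparable. In particular, for convex $\Omega$ and $f=0$, the quantity $1/T(\xi)$ is comparable to $\int_0^Rg(\xi,s)s^{-3}ds$, uniformly in $\xi$.
\end{corollary}

Next we consider the one-phase Stefan problem in $\R^n$ with unit latent heat. Initially the water occupies $\Omega$ and has temperature $u_0\in L^\infty(\Omega)$, where $u_0\ge0$ is not identically zero and is extended by zero. The time integral $w$ of the temperature solves the parabolic obstacle problem
\begin{equation}\label{stefan}
w\ge0,\qquad \partial_tw-\Delta w=u_0-\chi_{\{w>0\}\setminus\Omega},\qquad w(\cdot,0)=0 .
\end{equation}
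The solution is continuous, obeys the comparison principle, and satisfies $0\le\partial_tw\le\|u_0\|_\infty$; see \cite{FK,Fr}. We say that $\xi\in\partial\Omega$ waits if $w(\xi,t)=0$ for some $t>0$.

\begin{theorem}\label{mainS}
Let $\xi\in\partial\Omega$, and define $\Theta$ with $\mu=u_0\,dx$.
\begin{enumerate}
\item[(i)] If $\xi$ waits in \eqref{stefan}, then $\Theta(\xi)>0$. Conversely, if $\Theta(\xi)>0$ and $\eps>0$ is small, then the solution with initial temperature $\eps u_0$ vanishes at $\xi$ for all times.
\item[(ii)] If $u_0/G$ is bounded near $\xi$, then $\xi$ waits if and only if \eqref{wiener} holds.
\end{enumerate}
\end{theorem}

For general $u_0$, part (i) decides the question only up to the amplitude of $u_0$. Part (ii) has no such loss.

\section{Green function estimates}

In Sections 3--5, the constants $c,C>0$ depend only on $\Omega$, $x_*$ and $R$, unless a further dependence is indicated. We write $\approx$ for two-sided bounds with such constants. We fix $\xi\in\partial\Omega$ and omit it from the notation, writing $B_r$, $g(r)$, $\phi(r,\lambda)$, $\Lambda(r)$, and so on.

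For $y\in\partial\Omega$, let $A(y,r)$ be a ball of radius $r/(2M)$ whose double lies in $\Omega\cap B_r(y)$. Let $\omega^x$ be harmonic measure and $\omega=\omega^{x_*}$. The Martin kernel $K(x,z)=G(x,z)/G(z)$ extends continuously to $z\in\partial\Omega$, and $d\omega^x=K(x,\cdot)\,d\omega$; see \cite[Section 5]{JK}. For a measure $\nu$ on $\overline\Omega$ we write $K\nu(x)=\int K(x,z)\,d\nu(z)$. Thus $K(fG\,dx)=\cG f$, and $K(h\omega)$ is the harmonic function with boundary values $h$.

\begin{lemma}\label{nta}
There are $\alpha\in(0,1]$ and $N\ge1$ such that the following holds for $y\in\partial\Omega$, $r\le10^3R$, $x\in\Omega\cap B_r(y)$ and $\theta\in(0,1]$.
\begin{enumerate}
\item[(a)] We have $c(d(x)/r)^N\le G(x)/g(y,r)\le C(d(x)/r)^\alpha$ and $\omega(B_r(y))\approx r^{n-2}g(y,r)$.
\item[(b)] If $u\le1$ is subharmonic in $\Omega\cap B_{2r}(y)$ and $\limsup u\le0$ at every point of $\partial\Omega\cap B_{2r}(y)$, then $u(x)\le CG(x)/g(y,r)$.
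\item[(c)] If $u\ge0$ is superharmonic in $\Omega$ and $u\ge1$ on a ball of radius $\theta r$ in $\Omega\cap B_r(y)$, then $u(x)\ge c_\theta G(x)/g(y,r)$.
\item[(d)] For $z\in\overline\Omega$,
\[
K(x,z)\ge\frac{cG(x)}{r^{n-2}g(y,r)^2}\ \text{ if }z\in B_r(y),\qquad
K(x,z)\le\frac{C_\theta G(x)}{r^{n-2}g(y,r)^2}\ \text{ if }|x-z|\ge\theta r .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a)--(c) are standard forms of the Harnack chain inequality, the boundary H\"older and Carleson estimates, the comparison of $G$ with $\omega$, and the boundary Harnack principle; see \cite[Section 4]{JK} and \cite{Ai01}.

In (d) we may assume that $z\in\Omega$. The Green function is at least $cr^{2-n}$ on $A(y,r)\times A(y,r)$, and (c), applied in each variable, gives the lower bound. For the upper bound, the maximum principle in $z$ reduces matters to $|x-z|=\theta r/2$. The Green function is then at most $C_\theta r^{2-n}$ on $B_{\theta r/8}(x)\times B_{\theta r/8}(z)$; for $n=2$, compare with the complement of an exterior ball. In each variable we now apply (b) on a scale comparable to $\theta r$ if the point is close to $\partial\Omega$, and (a) otherwise.
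\end{proof}

By (a), the quantities $g(y,r)$ and $\omega(B_r(y))$ are doubling in $r$. The next lemma shows that $\sigma(B_r(y))$ is doubling as well.

\begin{lemma}\label{layer}
For $y\in\partial\Omega$ and $0<\rho\le r\le200R$,
\begin{gather}
\sigma(B_r(y))\approx\sigma(A(y,r))\approx r^{n-2}g(y,r)^2\approx g(y,r)\,\omega(B_r(y)),\label{sig}\\
\sigma\big(B_r(y)\cap\{d<\rho\}\big)\le C(\rho/r)^\alpha\sigma(B_r(y)).\label{lay}
\end{gather}
Moreover, for every $\rho>0$,
\begin{equation}\label{tors}
\cG\chi_{\{d\le\rho\}}\le C\rho^2\quad\text{in }\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Let $s\le r$ and let $\{y_i\}$ be a maximal $s$-separated subset of $\partial\Omega\cap B_{2r}(y)$. The balls $B_{2s}(y_i)$ have bounded overlap and cover $B_r(y)\cap\{s/2\le d<s\}$. By Lemma \ref{nta}(a), the $\sigma$-measure of this set is at most
\[
C\sum_is^{n-2}g(y_i,2s)^2\le C\Big(\frac sr\Big)^\alpha g(y,r)\sum_i\omega(B_{2s}(y_i))\le C\Big(\frac sr\Big)^\alpha r^{n-2}g(y,r)^2 .
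\]
We sum over $s=2^{-k}\rho$. Since $G\approx g(y,r)$ on $A(y,r)$, both \eqref{sig} and \eqref{lay} follow.

In \eqref{tors} we may assume that $\rho\le R$. The function $v=\cG\chi_{\{d\le\rho\}}$, extended by zero, is continuous and satisfies $\Delta v\ge-1$ in $\R^n$. It attains its maximum at a point $x$ with $d(x)\le\rho$, and it vanishes on a fixed portion of $B_{2\rho}(x)$. The mean value inequality gives $v(x)\le(1-c)v(x)+C\rho^2$.
\end{proof}

\begin{lemma}\label{Lam}
For $r\le R$ we have
\begin{equation}\label{Lamg}
\Lambda(r)g(r)\le Cr^2 .
\end{equation}
Condition \eqref{wiener} is equivalent to $\Lambda(R)>0$, and it implies that $\Lambda(r)\to\infty$ as $r\to0$.
\end{lemma}

\begin{proof}
By \eqref{lay} there is $\kappa>0$ such that $B_s\cap\{d\ge\kappa s\}$ carries at least half of $\sigma(B_s)$. For $e^{-3}r<s<r$ we have $G\ge cg(r)$ on the part of this set in $\Omega$. Hence $\lambda g(r)\ge Cr^2$ implies $\phi(s,\lambda)\ge1/2$ for these $s$, and $W(r,\lambda)\ge3/2$. This proves \eqref{Lamg}.

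Next let $0<\lambda<\lambda'$ and $x\in E_{\lambda'}\cap B_r$, and let $y$ be a nearest boundary point to $x$. For $\gamma\le1/2$ put $x'=y+\gamma(x-y)$, so that $d(x')=\gamma d(x)$. Harnack's inequality in the ball $B_{d(x)}(x)$ gives $G\ge c\gamma G(x)$ on $B'=B_{d(x')/2}(x')$, while $d\le2\gamma d(x)$ on $B'$. If $\gamma$ is a small multiple of $\lambda/\lambda'$, then $B'\subset E_\lambda$. Thus $E_\lambda$ carries a portion $c(\lambda/\lambda')$ of the $\sigma$-measure of $B_{2d(x)}(y)\subset B_{4r}$. Vitali's covering lemma and doubling yield
\[
\phi(r,\lambda')\le C(\lambda/\lambda')\,\phi(4r,\lambda).
\]
As $\phi\le1$, the finiteness of $W(R,\lambda)$ does not depend on $\lambda>0$. If this integral is finite, then it tends to zero with $\lambda$ by dominated convergence, and $W(r,\lambda)\to0$ as $r\to0$ for each $\lambda$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{sum}
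Let $r_0\le8R$ and $r_j=8^{-j}r_0$. For every measure $\nu\ge0$ on $\overline\Omega\cap B_{r_0}$,
\[
K\nu\ge c\,G\sum_{i=0}^j\frac{\nu(B_{r_i})}{\sigma(B_{r_i})}\qquad\text{in }\Omega\cap B_{r_j}.
\]
\end{lemma}

\begin{proof}
Let $x\in\Omega\cap B_{r_j}$ and $z\in\overline\Omega\cap B_{r_0}$, and let $k\le j$ be the largest index with $z\in B_{r_k}$. Lemma \ref{nta}(d) and \eqref{sig} give $K(x,z)\ge cG(x)/\sigma(B_{r_k})$. By \eqref{lay}, $\sum_{i\le k}1/\sigma(B_{r_i})\le C/\sigma(B_{r_k})$. It remains to integrate in $z$.
\end{proof}

\section{The sufficient condition}

In this section, a \emph{subsolution with source $f$} in a ball $B$ is a function $0\le w\in C(\overline B)$ such that
\[
\Delta w\ge\chi_{\{w>0\}\setminus\overline\Omega}-f\quad\text{in }B,
\]
where $f\ge0$ is bounded and vanishes outside $\Omega\cap B$. We first show that a small subsolution is much smaller outside $\Omega$.

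\begin{lemma}\label{small}
For every $\eps\in(0,1)$ there is $\eta=\eta(\eps)\in(0,1)$ with the following property. Let $x\notin\Omega$ and $\rho\le R$, and let $w$ be a subsolution in $B_\rho(x)$ with $f\le\eta$ and $w\le36\eta\rho^2$. Then $w(x)\le\eps\eta\rho^2$.
\end{lemma}

\begin{proof}
For $s\le\rho$, the set $B_s(x)\setminus\overline\Omega$ contains a ball of radius $2cs$. Let $z$ lie in the concentric ball of radius $cs$, and suppose that $w(z)>0$. The function $w-|\cdot-z|^2/(2n)$ is subharmonic in $\{w>0\}\cap B_{cs}(z)$ and positive at $z$. It is therefore positive somewhere on $\partial B_{cs}(z)$, which forces $s<C\sqrt\eta\,\rho$.

Hence $w$ vanishes on a fixed portion of $B_s(x)$ if $s\ge C\sqrt\eta\,\rho$. If also $s\le\rho/3$, the mean value inequality on balls of radius $2s$ gives
\[
\sup_{B_s(x)}w\le\theta\sup_{B_{3s}(x)}w+C\eta s^2
\]
with a fixed $\theta\in[1/2,1)$. By iteration, $w(x)\le C\theta^k\eta\rho^2$ whenever $3^{-k}\ge C\sqrt\eta$. We choose first $k$ and then $\eta$.
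\end{proof}

The next lemma estimates the boundary values of a subsolution on one scale. Its constants do not depend on $\eps$ or $\eta$.

\begin{lemma}\label{key}
Let $\eps>0$ be sufficiently small, $\eta=\eta(\eps)$ and $8r\le R$. Let $w$ be a subsolution in $B_{8r}$ with $f\le\eps\eta$ and $w\le\eta r^2$. Let $m$ be the restriction of $w\omega$ to $B_{8r}$, and $\nu=m+fG\,dx$. Suppose that for some $\lambda>0$,
\begin{equation}\label{hyp}
w\le\lambda G+K\nu\quad\text{in }\Omega\cap B_{2r}.
\end{equation}
Then
\begin{align}
\sup_{B_r}w&\le C\eps\eta r^2+C\Big(\lambda+\frac{\nu(B_{8r})}{\sigma(B_{8r})}\Big)g(r),\label{keysup}\\
m(B_r)&\le C\eps\Big(\lambda\,\sigma(E_{C\lambda/\eta}\cap B_{2r})+\nu(B_{8r})\Big).\label{keym}
\end{align}
\end{lemma}

\begin{proof}
Step 1: \emph{Proof of \eqref{keysup}.}
Lemma \ref{small} with $\rho=r$ gives $w\le\eps\eta r^2$ in $B_{2r}\setminus\Omega$. By this bound and \eqref{tors}, the part of $\nu$ in $B_{2r}$ contributes at most $C\eps\eta r^2$ to $K\nu$. By Lemma \ref{nta}(d) and \eqref{sig}, the rest contributes at most $Cg(r)\nu(B_{8r})/\sigma(B_{8r})$ in $\Omega\cap B_r$. Now \eqref{keysup} follows from \eqref{hyp}.

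Step 2: \emph{A stopping radius.}
For $y\in\partial\Omega\cap B_r$ with $w(y)>0$, let $\rho(y)$ be the largest $\rho\in(0,r]$ such that $\max_{\overline{B_\rho(y)}}w\ge\eta\rho^2$. Since $w\le\eta r^2$, maximality gives
\begin{equation}\label{stop}
w(z)\le\eta\max\{\rho(y),|z-y|\}^2\quad\text{for }z\in B_{8r}.
\end{equation}
By Vitali's lemma there are disjoint balls $D_i=B_{\rho_i}(y_i)$, $\rho_i=\rho(y_i)$, such that the balls $5D_i$ cover $\{w>0\}\cap\partial\Omega\cap B_r$. By \eqref{stop} we have $w\le36\eta\rho_i^2$ in $6D_i\subset B_{7r}$. Lemma \ref{small} yields
\begin{equation}\label{gain}
w\le\eps\eta\rho_i^2\ \text{ in }5D_i\setminus\Omega,\qquad\text{and so}\qquad m(5D_i)\le C\eps\eta\rho_i^2\,\omega(D_i).
\end{equation}
Choose $x_i\in\overline{D_i}$ with $w(x_i)\ge\eta\rho_i^2$. By \eqref{gain}, $x_i\in\Omega\cap B_{2r}$.

Step 3: \emph{Only deep mass matters at $x_i$.}
Define the depth of $z\in\overline\Omega\cap B_{8r}$ by
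\[
\ell(z)=d(z)\ \text{ if }z\in\Omega,\qquad \ell(z)=10\sqrt{w(z)/\eta}\ \text{ if }z\in\partial\Omega .
\]
At boundary points with $\ell\le5\rho_i$ we have $w\le\eta\rho_i^2/4$. By \eqref{tors}, the set $\{\ell\le5\rho_i\}$ thus contributes at most $(\frac14+C\eps)\eta\rho_i^2\le\frac12\eta\rho_i^2$ to $K\nu(x_i)$. On the other hand, \eqref{gain} with $\eps\le1/4$ and \eqref{stop} show that
\begin{equation}\label{far}
\ell(z)>5\rho_i\quad\Longrightarrow\quad|z-y_i|\ge\max\{5\rho_i,\ \ell(z)/10\}.
\end{equation}
For such $z$ we apply Lemma \ref{nta}(d) with centre $y_i$ and radius $|z-y_i|$. Then \eqref{hyp} at $x_i$ gives
\begin{equation}\label{rho}
\eta\rho_i^2\le Cg(y_i,\rho_i)(\lambda+I_i),\qquad\text{where}\quad I_i=\int_{\{\ell>5\rho_i\}}\frac{d\nu(z)}{\sigma(B_{|z-y_i|}(y_i))}.
\end{equation}
By \eqref{gain} and \eqref{sig}, $m(5D_i)\le C\eps(\lambda+I_i)\sigma(D_i)$. If $I_i\le\lambda$, then \eqref{rho} shows that $A(y_i,\rho_i)\subset E_{C\lambda/\eta}$, so that $\sigma(D_i)\le C\sigma(E_{C\lambda/\eta}\cap D_i)$. Whether or not $I_i\le\lambda$, we obtain
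\begin{equation}\label{each}
m(5D_i)\le C\eps\big(\lambda\,\sigma(E_{C\lambda/\eta}\cap D_i)+I_i\,\sigma(D_i)\big).
\end{equation}

Step 4: \emph{Summation.}
The balls $D_i$ are disjoint and lie in $B_{2r}$. By \eqref{each} and Fubini's theorem, \eqref{keym} follows once we show that for every $z$,
\begin{equation}\label{pack}
\sum_{i:\ 5\rho_i<\ell(z)}\frac{\sigma(D_i)}{\sigma(B_{|z-y_i|}(y_i))}\le C .
\end{equation}
Put $s_k=2^k\ell(z)/10$. By \eqref{far}, each index in this sum satisfies $s_k\le|z-y_i|<2s_k$ for some $k\ge0$. Fix $k$ and one index $i_0$ of the corresponding group. All balls of the group lie in $B_{5s_k}(y_{i_0})\cap\{d<\ell(z)/5\}$. By doubling, their denominators in \eqref{pack} are comparable to $\sigma(B_{5s_k}(y_{i_0}))$. By \eqref{lay}, the group contributes at most $C2^{-k\alpha}$. This proves \eqref{pack}.
\end{proof}

Iterating Lemma \ref{key} gives the main result of this section.

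\begin{proposition}\label{suff}
There is $\delta=\delta(\Omega,x_*,R)>0$ with the following property. Let $r_0\le R$, and let $w$ be a subsolution in $B_{r_0}$ with source $f\le\delta$. If
\begin{equation}\label{suffhyp}
\frac{\sup_{B_{r_0}}w}{g(r_0)}+\inf_{\Omega\cap B_r}\frac{\cG f}{G}\le\delta\Lambda(r)\qquad\text{for all }0<r\le r_0,
\end{equation}
then $w(\xi)=0$.
\end{proposition}

\begin{proof}
Step 1: \emph{The levels.}
We may assume that $S=\sup_{B_{r_0}}w>0$. Let $m$ be the restriction of $w\omega$ to $B_{r_0}$, and $\nu=m+fG\,dx$. Put $r_j=8^{-j}r_0$ and
\[
a_j=\frac{m(B_{r_j})}{\sigma(B_{r_j})},\qquad b_j=\frac1{\sigma(B_{r_j})}\int_{B_{r_j}}fG\,dx,\qquad P_j=\frac S{g(r_0)}+\sum_{i=0}^jb_i .
\]
By \eqref{sig}, $a_0\le C_0P_0$ for a constant $C_0$. Lemma \ref{sum}, \eqref{suffhyp} and \eqref{Lamg} give
\begin{equation}\label{Pj}
P_j\le C\delta\Lambda(r_j),\qquad P_j\,g(r_j)\le C\delta r_j^2 .
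\end{equation}
The function $w-K\nu$ is subharmonic in $\Omega\cap B_{r_0}$, is at most $S$, and tends to zero on $\partial\Omega\cap B_{r_0}$. By Lemma \ref{nta}(b), it is at most $CSG/g(r_0)$ in $\Omega\cap B_{r_0/2}$. We estimate the parts of $\nu$ in the annuli $B_{r_i}\setminus B_{r_{i+1}}$, $i<j$, by Lemma \ref{nta}(d). This gives
\begin{equation}\label{level}
w\le C\Big(P_j+\sum_{i=0}^ja_i\Big)G+K\big(\nu|_{B_{r_j}}\big)\qquad\text{in }\Omega\cap B_{2r_{j+1}}.
\end{equation}

Step 2: \emph{The induction.}
We shall fix a small $\eps$, take $\eta=\eta(\eps)$, and then choose $\delta\le\eps\eta$ small. The constants $C$ below are independent of these three numbers and of $j$. We claim that for all $j\ge0$,
\begin{equation}\label{ind}
\sup_{B_{r_j}}w\le\eta r_{j+1}^2,\qquad\sum_{i=0}^ja_i\le2C_0P_j .
\end{equation}
For $j=0$ this holds if $\delta$ is small, because $S\le C\delta r_0^2$ by \eqref{Pj}. Assume \eqref{ind} for all indices up to $j$. By \eqref{level}, Lemma \ref{key} applies for each $i\le j$ with $r=r_{i+1}$ and $\lambda=CP_i$. From \eqref{keysup} and \eqref{Pj} we get
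\[
\sup_{B_{r_{j+1}}}w\le C\eps\eta r_{j+1}^2+CP_jg(r_j)\le C\eps\eta r_{j+1}^2\le\eta r_{j+2}^2
\]
for small $\eps$. From \eqref{keym} we get
\begin{equation}\label{rec}
a_{i+1}\le C\eps\big(P_i\,\phi(2r_{i+1},C_1P_i/\eta)+a_i+b_i\big),\qquad i\le j,
\end{equation}
with a constant $C_1$.

Step 3: \emph{Summing the increments.}
For $k\in\mathbb Z$, consider the indices $i\le j$ with $2^k\le P_i<2^{k+1}$, and let $i_k$ be the first of them. By \eqref{Pj}, the number $\lambda_k=2^{k+1}C_1/\eta$ is less than $\Lambda(r_{i_k})$ if $\delta/\eta$ is small. By doubling, $\phi(2r_{i+1},\lambda_k)\le C\phi(s,\lambda_k)$ for $2r_{i+1}<s<r_i$. Therefore
\[
\sum_{i\ge i_k}\phi(2r_{i+1},\lambda_k)\le CW(r_{i_k},\lambda_k)\le C .
\]
Adding the groups, we find that
\[
\sum_{i=0}^jP_i\,\phi(2r_{i+1},C_1P_i/\eta)\le C\sum_{2^k\le P_j}2^k\le CP_j .
\]
Now \eqref{rec} and \eqref{ind} give $\sum_{i=0}^{j+1}a_i\le C_0P_0+C\eps P_j\le2C_0P_{j+1}$ for small $\eps$. This proves \eqref{ind} for all $j$, and its first inequality gives $w(\xi)=0$.
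\end{proof}

\section{The necessary condition}

Throughout this section $L\ge1$, and $w\in C(\overline{B_{8R}})$ satisfies
\begin{equation}\label{nec}
w\ge0,\qquad|\Delta w|\le L\ \text{ in }B_{8R},\qquad w(\xi)=0 .
\end{equation}
We denote by $m$ the restriction of $w\omega$ to $B_{8R}$ and put $\beta=\alpha/2$. Constants may now also depend on $L$. The first lemma shows that the boundary mass grows superlinearly with a lower bound for $w/G$.

\begin{lemma}\label{low}
Let $r\le R$, and suppose that $w\ge\lambda G$ in $\Omega\cap B_{8r}$. Then for $0<\tau\le c\lambda$,
\[
\sigma(E_\tau\cap B_r)\le C\tau^\beta\lambda^{-1-\beta}\,m(B_{8r}).
\]
\end{lemma}

\begin{proof}
If $B_{2s}(y)\subset B_{8R}$, Harnack's inequality gives
\begin{equation}\label{har}
\sup_{B_s(y)}w\le C_n\Big(\inf_{B_s(y)}w+Ls^2\Big).
\end{equation}
Put $H=2C_nL$. Since $w(\xi)=0$, we have $w\le Hr^2$ in $B_r$. Assume that $\kappa=(H\tau/\lambda)^{1/2}\le1/2$. For $x\in E_\tau\cap B_r$, let $y\in B_{2r}$ be a nearest boundary point and put $s=d(x)/\kappa$. Then $x\in B_s(y)$ and
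\[
Hs^2=\frac{\lambda d(x)^2}{\tau}<\lambda G(x)\le w(x)\le Hr^2 .
\]
Thus $s<r$ and $\sup_{B_s(y)}w\ge\lambda g(y,s)\ge Hs^2$. By \eqref{har}, $w\ge\lambda g(y,s)/(2C_n)$ throughout $B_s(y)$. Hence \eqref{sig} gives
\[
m(B_s(y))\ge c\lambda\,\sigma(B_s(y)).
\]
By Vitali's lemma, we can select disjoint balls $D_i=B_{s_i}(y_i)\subset B_{3r}$ from this family so that every ball of the family meets some $D_i$ of at least half its radius. Every $x\in E_\tau\cap B_r$ then lies in one of the sets $5D_i\cap\{d<3\kappa s_i\}$. By \eqref{lay},
\[
\sigma(E_\tau\cap B_r)\le C\kappa^\alpha\sum_i\sigma(D_i)\le C\kappa^\alpha\lambda^{-1}m(B_{8r}).\qedhere
\]
\end{proof}

\begin{proposition}\label{necprop}
Assume \eqref{nec}. If $Lw\ge tp_0+Km$ in $\Omega\cap B_{8R}$ for some $t>0$, then $t\le C\,\Theta(\xi)$.
\end{proposition}

\begin{proof}
Fix $r\le R$. Since $p_0\ge cF(r)g(r)$ on $A(\xi,r)$, Lemma \ref{nta}(c) gives $p_0\ge cF(r)G$ in $\Omega\cap B_{8r}$. The same lemma shows that $F(r)>0$. Put
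\[
r_j=8^{1-j}r,\qquad Z_{-1}=tF(r),\qquad Z_j=Z_{j-1}+\frac{m(B_{r_j})}{\sigma(B_{r_j})}\quad(j\ge0).
\]
By the hypothesis and Lemma \ref{sum}, $w\ge cZ_jG$ in $\Omega\cap B_{r_j}$. For $\tau\le cZ_{-1}$, Lemma \ref{low} and doubling now yield
\[
\phi(r_{j+1},\tau)\le C\tau^\beta\,\frac{Z_j-Z_{j-1}}{Z_j^{1+\beta}},\qquad j\ge0 .
\]
Consequently,
\[
W(r,\tau)\le C\sum_{j\ge0}\phi(r_{j+1},\tau)\le C\tau^\beta\int_{Z_{-1}}^\infty\frac{dZ}{Z^{1+\beta}}\le C\Big(\frac\tau{tF(r)}\Big)^\beta .
\]
The right-hand side is at most $1$ if $\tau$ is a small multiple of $tF(r)$. Hence $\Lambda(r)\ge ctF(r)$ for all $r\le R$.
\end{proof}

\section{Proof of the main results}

From now on constants may also depend on the source.

\begin{proof}[Proof of Theorem \ref{main}]
The function $p_0$ is positive and superharmonic, and $g(R)\approx1$ uniformly in $\xi$. Lemma \ref{nta}(c) and \eqref{Lamg} therefore give
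\begin{equation}\label{basic}
F(r)\ge F(R)\ge c,\qquad\Theta(\xi)\le C .
\end{equation}

For $t\le1$ the function $tw_1$ is admissible in Definition \ref{weak}, so $w_t\le tw_1\le Ct$ in $B_R$. By \eqref{obst}, $w_t$ is a subsolution in $B_R$ with source $tf\chi_{B_R}$. The left-hand side of \eqref{suffhyp} with $r_0=R$ is at most $Ct+tF(r)\le CtF(r)$. Suppose that $0<t\le c\,\Theta(\xi)$ with $c$ small. Then $t\le1$ and $tf\le\delta$ by \eqref{basic}, and \eqref{suffhyp} holds. Proposition \ref{suff} gives $w_t(\xi)=0$. Hence $T(\xi)\ge c\,\Theta(\xi)$.

Conversely, let $0<t<\min\{T(\xi),1\}$. Then $w_t$ satisfies \eqref{nec} with $L=1+\|f\|_\infty$. In $\Omega$, the function $w_t-tp_0$ is harmonic with boundary values $w_t$, so that $w_t\ge tp_0+Km$. Proposition \ref{necprop} shows that $\min\{T(\xi),1\}\le C\,\Theta(\xi)$. If $\cG_D$ is the Green operator of a ball $D\supset\overline\Omega$, the maximum principle gives
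\[
w_t\ge t\,\cG_D\mu-\cG_D1\ge ct-C\quad\text{on }\partial\Omega
\]
for all $t>0$. Thus $T(\xi)\le C$, and \eqref{twosided} follows.

If $f=0$, then $F\approx1$ by \eqref{basic} and Lemma \ref{nta}(b). Hence $\Theta(\xi)\approx\Lambda(R)$, and Lemma \ref{Lam} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{convex}]
Let $\Omega$ be Lipschitz, $s\le R$ and $\rho\le s/2$. A maximal $\rho$-separated set $\{y_i\}\subset\partial\Omega\cap B_{s/2}$ has at most $C(s/\rho)^{n-1}$ points. By Lemma \ref{nta}(a), if $c_0$ is small, the balls $B_\rho(y_i)$ with $g(y_i,\rho)\le c_0g(s)\rho/s$ carry at most half of $\omega(B_{s/2})$. For the remaining indices, the balls $A(y_i,\rho/2)\subset B_s$ are disjoint and satisfy
\[
\sum_i\sigma(A(y_i,\rho/2))\ge c\,\frac{\rho\,g(s)}{s}\sum_i\omega(B_\rho(y_i))\ge c\,\frac\rho s\,\sigma(B_s).
\]
They lie in $E_\lambda$ if $\rho=c\lambda g(s)/s$ with $c$ small. For $s\le r$ and $0<\lambda<\Lambda(r)$, this choice of $\rho$ is admissible by \eqref{Lamg}. Therefore $\phi(s,\lambda)\ge c\lambda g(s)/s^2$. Integrating in $s$, we obtain
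\[
\int_0^r\frac{g(s)}{s^3}\,ds\le\frac C{\Lambda(r)} .
\]

If $\Omega$ is convex, comparison in a half-ball bounded by a supporting hyperplane gives $G\le Cg(s)d/s$ in $B_s$. Hence $E_\lambda\cap B_s\subset\{d\le C\lambda g(s)/s\}$, and this set has volume at most $C\lambda g(s)s^{n-2}$. It follows that $\sigma(E_\lambda\cap B_s)\le C\lambda g(s)^3s^{n-4}$, that is, $\phi(s,\lambda)\le C\lambda g(s)/s^2$. Thus $1/\Lambda(r)\approx\int_0^rg(s)s^{-3}ds$. The corollary now follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainS}]
Step 1: \emph{Averaging in time.}
Suppose that $w(\xi,t_0)=0$, and let constants depend on $t_0$. The temperature $\partial_tw$ is a positive solution of the heat equation in $\Omega\times(0,\infty)$. Let $x\in\Omega$ and let $y$ be a nearest boundary point. We apply the parabolic Harnack inequality along chains joining $x$ to the successive balls $A(y,2^id(x))$, up to a small fixed radius $r'$. Each step loses a fixed factor, and the total time lag is at most $Cr'^2\le t_0/8$. Hence there is $k\ge2$ such that $\partial_tw\ge cd^k$ in $\Omega\times[t_0/4,t_0/2]$. Define
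\[
v=\int_0^{t_0}\psi(t)\,w(\cdot,t)\,dt,\qquad\psi(t)=(k+1)t_0^{-k-1}(t_0-t)^k .
\]
By \eqref{stefan}, $v$ satisfies \eqref{nec} with $L=1+\|u_0\|_\infty$. In $\Omega$ we have $v\ge cd^k$ and $-\Delta v+Vv=u_0$, where, by H\"older's inequality,
\[
Vv=\int_0^{t_0}\psi\,\partial_tw\,dt=\int_0^{t_0}|\psi'|\,w\,dt\le Cv^{1-1/k}.
\]
Thus $0\le V\le C/d$.

Step 2: \emph{Removing the potential $V$.}
Let $h=p_0+K(v\omega)$. This function is bounded, continuous and superharmonic in $\Omega$, and $h\ge v\ge cd^k$. As in \cite{CM}, we decompose $\Omega$ into the sets $S_j=\{2^{-j}\le h<2^{1-j}\}$, $j\ge j_0$. On $S_j$ we have $d\le C2^{-j/k}$. A dyadic summation of \eqref{tors} gives $\cG(d^{-1}\chi_{\{d\le\rho\}})\le C\rho$. Hence
\[
\cG(Vh\chi_{S_j})\le C2^{-j/k}2^{-j}\le C2^{-j/k}h\qquad\text{on }\{h\ge2^{-j}\}.
\]
In the rest of $\Omega$ the left-hand side is harmonic, and it tends to zero on $\partial\Omega$. By the maximum principle, it is at most $C2^{-j/k}h$ there too. Summing over $j$, we get $\cG(Vh)\le Ch$.

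Let $X$ be the Brownian motion generated by $\Delta$, let $\zeta$ be its exit time from $\Omega$, and put $J_s=\int_0^sV(X_u)\,du$. By the Feynman--Kac formula,
\[
v(x)=\mathbb E_x\Big[\int_0^\zeta e^{-J_s}u_0(X_s)\,ds+e^{-J_\zeta}v(X_\zeta)\Big].
\]
With $1$ in place of $e^{-J}$, the right-hand side equals $h(x)$. With $J$ in place of $e^{-J}$, it equals $\cG(Vh)(x)$ by the Markov property. Jensen's inequality gives the known bound (see \cite{GH})
\[
v\ge h\exp\big(-\cG(Vh)/h\big)\ge ch .
\]
Proposition \ref{necprop}, with $t=1$ and a larger $L$, now shows that $\Theta(\xi)>0$.

Conversely, let $\Theta(\xi)>0$ and $0<\eps<T(\xi)$, where $T(\xi)>0$ is the Hele-Shaw waiting time for $\mu=u_0\,dx$. The function $w_\eps$ of Definition \ref{weak} is a stationary solution of the equation in \eqref{stefan} with $\eps u_0$ in place of $u_0$. By comparison it dominates the solution starting from zero, and it vanishes at $\xi$. This proves (i).

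Step 3: \emph{Proof of} (ii).
If $\xi$ waits, then $\Lambda(R)>0$ by (i), and \eqref{wiener} holds by Lemma \ref{Lam}. Conversely, assume \eqref{wiener}, and let $u_0\le CG$ in $B_{s_0}$, where $s_0\le R$. Put $s_j=8^{-j}s_0$ and let $x$ be the centre of $A(\xi,s_{j+1})$. We split $u_0$ into its parts in $B_{s_j}$, in the annuli $B_{s_i}\setminus B_{s_{i+1}}$ with $i<j$, and outside $B_{s_0}$. Note that $\int_{B_s}G^2dx\le s^2\sigma(B_s)$. By \eqref{tors} and Lemma \ref{nta}(d),(b),
\[
p_0(x)\le Cs_j^2g(s_j)+CG(x)\sum_{i<j}s_i^2+CG(x)\le CG(x).
\]
Hence $F$ is bounded. Since $\Lambda(r)\to\infty$ as $r\to0$, we can fix $r_0\le s_0$ such that $\sup_rF(r)\le\delta\Lambda(r_0)/2$ and $u_0\le\delta$ in $B_{r_0}$. As $\partial_tw\ge0$, the function $w(\cdot,t)$ is a subsolution in $B_{r_0}$ with source $u_0\chi_{B_{r_0}}$ for almost every $t$. As $w(\cdot,t)\le t\|u_0\|_\infty$, condition \eqref{suffhyp} holds for small $t$. By Proposition \ref{suff}, $\xi$ waits.
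\end{proof}

Finally, we show that convexity cannot be dropped from Corollary \ref{convex}, and that the order of growth of the initial pressure at a point does not decide whether the point waits.

\begin{theorem}
There are bounded Lipschitz domains $\Omega',\Omega''\subset\R^2$ with $0$ on the boundary such that $g(0,r)\approx r^2(\log\frac1r)^{-7/6}$ as $r\to0$ in both. For any point source, $T(0)>0$ in $\Omega'$ and $T(0)=0$ in $\Omega''$.
\end{theorem}

\begin{proof}
Let $\vartheta$ be an odd function on $\R$ with $\vartheta=\pi/3$ on $(e^{-7},\infty)$. On $I_j=(e^{-j-1},e^{-j})$, $j\ge7$, we make one of two choices. The first is $\vartheta=\frac\pi4(1+\frac7{6j})$. The second is
\[
\vartheta=\tfrac\pi3\ \text{ on }(e^{-j-1},x_j),\qquad\vartheta=-\tfrac\pi3\ \text{ on }(x_j,e^{-j}),\qquad x_j=\exp\big(-j-\tfrac18+\tfrac7{16j}\big).
\]
In both cases $|\vartheta|\le\pi/3$ and $\frac2\pi\int_{I_j}\vartheta(x)\frac{dx}x=\frac12+\frac7{12j}$. Define the Schwarz--Christoffel map of the upper half-plane by
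\[
\Phi(0)=0,\qquad\log\Phi'(z)=\frac1\pi\int_\R\Big(\frac1{x-z}-\frac x{x^2+1}\Big)\vartheta(x)\,dx .
\]
Then $\arg\Phi'$ is the Poisson integral of $\vartheta$, so $\Phi$ maps conformally onto the region above a Lipschitz graph. Cutting this region off by a high horizontal line, we obtain $\Omega'$ for the first choice and $\Omega''$ for the second. By the boundary Harnack principle, $G(\Phi(z))\approx\operatorname{Im}z$ near $0$. By Koebe's theorem, $d(\Phi(z))\approx|\Phi'(z)|\operatorname{Im}z$ there.

For small $y>0$,
\[
|\Phi'(iy)|\approx\exp\Big(\frac2\pi\int_y^1\vartheta(x)\frac{dx}x\Big)\approx y^{-1/2}\Big(\log\frac1y\Big)^{7/12}.
\]
Hence both $|\Phi(iy)|$ and $d(\Phi(iy))$ are comparable to $y^{1/2}(\log\frac1y)^{7/12}$. Lemma \ref{nta}(a) gives the stated behaviour of $g(0,r)$. In the first case $\vartheta$ is nondecreasing, so $\Omega'$ is convex, and $T(0)>0$ by Corollary \ref{convex}.

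In the second case put $r_j=e^{-j/2}j^{7/12}$, so that $\sigma(B_{r_j}(0))\approx e^{-2j}$. The function $\vartheta$ jumps by $-2\pi/3$ at $x_j$, and its other jumps are at distance at least $ce^{-j}$ from $x_j$. Thus $|\Phi'(x_j+i\kappa e^{-j})|\approx\kappa^{2/3}|\Phi'(ie^{-j})|$ for $0<\kappa\le1$. The point $q_j=\Phi(x_j+i\kappa e^{-j})$ therefore satisfies
\[
|q_j|\le Cr_j,\qquad G(q_j)\approx\kappa e^{-j},\qquad d(q_j)\approx\kappa^{5/3}r_j,\qquad\frac{G(q_j)}{d(q_j)^2}\approx(\kappa^2j)^{-7/6}.
\]
Take $\kappa=cj^{-1/2}$ with $c$ small. Then the disc $B_{d(q_j)/2}(q_j)$ lies in $E_1$, and its $\sigma$-measure is comparable to $e^{-2j}/j$. It follows that $\phi(0,s,1)\ge c/j$ for $Cr_j<s<2Cr_j$ and all large $j$. These intervals have bounded overlap, so \eqref{wiener} fails. By Theorem \ref{main}, $T(0)=0$ in $\Omega''$.
\end{proof}

\end{document}
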